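\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\medskip\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1.}}

\begin{document}
\title{Fourier Law for a Gas at Fixed Density\\ and the Boltzmann Conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A gas fills a vessel $L\Omega\subset\R^3$ whose wall has the non-uniform temperature $1+\delta\vartheta$. The molecules obey Newton's equations with a repulsive pair potential, and also undergo random binary collisions which conserve momentum and energy. Let $G_L$ be the heat conductance of the stationary state in linear response, and let $\theta$ be the harmonic extension of $\vartheta$. At fixed small density and for any collision rate we prove that
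\[
c\int_\Omega|\nabla\theta|^2\le\liminf_{L\to\infty}\frac{G_L}{L}\le\limsup_{L\to\infty}\frac{G_L}{L}\le C\int_\Omega|\nabla\theta|^2 .
\]
Thus this three dimensional fluid has normal heat conduction in the thermodynamic limit. When the random collisions are the only interaction, we identify the conductivity. If the Boltzmann limit is taken \emph{after} $L\to\infty$, the temperature becomes harmonic and the heat flux obeys the Fourier law with the Chapman--Enskog coefficient. The hard sphere cross section is included. The proofs combine a Dirichlet principle with a multiscale $H^{-1}$ estimate at frozen positions.
\end{abstract}

\tableofcontents

\section{Introduction and notation}

The Fourier law
\begin{equation}\label{fourier}
q=-\kappa\nabla_x\theta
\end{equation}
is expected to describe a gas whose container is much larger than its mean free path. For the steady Boltzmann equation between two plates at nearby temperatures, it was proved in the limit of small Knudsen number in \cite{ELM}. Esposito, Guo, Kim and Marra \cite{EGKM} constructed the steady solution in a general vessel with wall temperature $1+\delta\vartheta$, at any fixed Knudsen number. From its first order term in $\delta$, and from numerical data, they predicted that (\ref{fourier}) fails in the kinetic regime. Behind both works stands the problem of proving (\ref{fourier}) for the molecules themselves \cite{BLR}.

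The Boltzmann equation cannot settle that problem. It is derived by sending to infinity the number of molecules in a cube of one mean free path, while the time stays bounded \cite{La,DHM}. For random collisions and a large mean free path, the same limit was taken in the stationary state in \cite{CPW}. In a given gas, however, this number is fixed, and it is the vessel which grows. Fluctuations of velocity and temperature, of all wavelengths up to the size of the vessel, then carry heat by convection. This effect is absent from the Boltzmann equation. It is believed to make the conductivity of a momentum conserving system infinite in dimensions one and two, and to leave it finite in dimension three. Simulations of a fluid with random collisions support the last claim \cite{LHL}.

Rigorous results at fixed density mostly concern dynamics with a conservative noise. For a Hamiltonian fluid with random exchanges of momentum, Olla, Varadhan and Yau \cite{OVY} derived the Euler equations, which contain no heat conduction. Dissipative equations were obtained for stochastic lattice gases in \cite{EMY}. The closest work to ours is that of Basile, Bernardin and Olla \cite{BBO} on crystals with a noise conserving momentum and energy. They computed the Green--Kubo conductivity in the harmonic case and gave upper bounds in the anharmonic case, which are finite in dimension three. We know of no corresponding bound for a fluid in the continuum, and of no derivation of the Boltzmann conductivity in which the infinite volume limit comes first. We prove both here, for the stationary state maintained by a non-isothermal wall.

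\medskip
Let $\Omega\subset\R^3$ be a bounded connected open set with smooth boundary, and $\Omega_L=L\Omega$. We consider $N$ molecules $(x_i,v_i)\in\Omega_L\times\R^3$, and write $\xi_i=\xi(x_i/L)$ for a function $\xi$ on $\overline\Omega$. Let $V\in C_c^\infty(\R^3)$ be radial and non-negative. The Newtonian motion, with specular reflection at $\partial\Omega_L$, is generated by
\[
A=\sum_iv_i\cdot\nabla_{x_i}-\sum_{i\ne j}\nabla V(x_i-x_j)\cdot\nabla_{v_i}.
\]
A random collision replaces $(v_i,v_j)$ by
\[
v_i'=\frac{v_i+v_j}2+\frac{|v_i-v_j|}2\sigma,\qquad v_j'=\frac{v_i+v_j}2-\frac{|v_i-v_j|}2\sigma,
\]
with $\sigma$ uniform on $\mathbf S^2$. We denote the average over $\sigma$ by $\Pi_{ij}$. Fix $0\le\gamma\le1$ and $z>0$, and set
\[
S=\frac1z\sum_{i<j}\varphi_{ij}B_{ij}(\Pi_{ij}-1),\quad \varphi_{ij}=\varphi(x_i-x_j),\quad\varphi(x)=\frac{e^{-|x|}}{8\pi},\quad B_{ij}=|v_i-v_j|^\gamma .
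\]
Note that $\int\varphi=1$. The case $\gamma=1$ is the hard sphere cross section.

The wall acts on the molecules with the same range as the collisions. Put
\[
\alpha(x)=\int_{\R^3\setminus\Omega_L}\varphi(x-y)\,dy,\qquad \mu_T(v)=(2\pi T)^{-3/2}e^{-|v|^2/2T},\qquad\mu=\mu_1 .
\]
Given $\vartheta\in C^\infty(\overline\Omega)$, let $E_i^\delta$ be the integration of $v_i$ against $\mu_{1+\delta\vartheta_i}$, and let $E_i=E_i^0$. With a collision rate $\lambda>0$, the full generator is
\begin{equation}\label{generator}
\cL_\delta=A+\lambda S+\lambda\sum_i\alpha(x_i)(E_i^\delta-1).
\end{equation}
The last term decays exponentially with the distance from the wall. The first two conserve energy and, away from the wall, momentum.

For $\delta=0$ the canonical Gibbs measure $\nu_N$ at temperature $1$ is invariant. We give $N$ its grand canonical law with activity $z$, and write $\PP$ and $\E$ for the resulting law of the positions. The mean density is then comparable to $z$. Averages over the velocities at fixed positions are denoted by $\av{\,\cdot\,}$, and $(f,g)=\E\av{fg}$. We also set
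\[
\ee(v)=\frac{|v|^2-3}2,\qquad \jj(v)=\frac{|v|^2-5}2\,v .
\]

By Proposition \ref{stationary}, for each $N$ and small $\delta$ there is a unique stationary density $\Psi_\delta\in L^2(\nu_N)$, and $\Psi_\delta=1+\delta u+O(\delta^2)$. Molecule $i$ receives heat from the wall at the rate $\lambda\alpha(x_i)[\frac32\delta\vartheta_i-\ee(v_i)]$. We weight this heat by $\vartheta_i$, take the first order in $\delta$ of its stationary mean, and average over $N$. This defines the \emph{conductance}
\begin{equation}\label{defG}
G_L=\frac32\lambda\,\E\sum_i\alpha(x_i)\vartheta_i^2-\lambda\Big(u,\sum_i\alpha(x_i)\vartheta_i\ee(v_i)\Big).
\end{equation}
To leading order, $\delta^2G_L$ is the entropy production. If $\vartheta=1$ near one wall and $\vartheta=0$ near a second one, $\delta G_L$ is the heat current between them. Let $\theta$ be the harmonic function in $\Omega$ equal to $\vartheta$ on $\partial\Omega$, and
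\[
\cE=\int_\Omega|\nabla\theta|^2dx .
\]
The law (\ref{fourier}) predicts $G_L\sim\kappa L\cE$, that is, a current of order $\delta/L$ per unit area. A ballistic gas would have $G_L$ of order $L^2$.

\begin{theorem}\label{main1}
There is $z_0(V)>0$, with $z_0(0)=\infty$, such that the following holds for $0<z<z_0(V)$. There are constants $c,C>0$, depending only on $V$, $z$ and $\gamma$, such that for all $\lambda>0$, $\Omega$ and $\vartheta$,
\[
c\,\lambda\,\cE\ \le\ \liminf_{L\to\infty}\frac{G_L}L\ \le\ \limsup_{L\to\infty}\frac{G_L}L\ \le\ C\Big(\lambda+\frac1\lambda\Big)\cE .
\]
\end{theorem}

For $V=0$, (\ref{generator}) is a Kac gas, of the kind used in direct simulations of the Boltzmann equation. Its mean free path is of order $1/\lambda$, so the Knudsen number is $1/(\lambda L)$. The Boltzmann regime is $z\to\infty$, $\lambda\to0$: many molecules lie within the collision range, and this range is short compared with the mean free path. With $B=|v-v_*|^\gamma$ and $\Pi$ the average over $\sigma$, the linearized Boltzmann operator is
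\[
\sL g(v)=\int_{\R^3}B\,(1-\Pi)(g+g_*)\,\mu(v_*)\,dv_* .
\]
The Chapman--Enskog conductivity of this gas is
\[
\kappa_0=\frac z\lambda\,\kappa_B,\qquad\kappa_B=\av{\jj_1\,\sL^{-1}\jj_1}.
\]
For smooth $\psi$ and $\xi$ on $\overline\Omega$, the first order temperature and kinetic heat flux of the particle system are given, in macroscopic units, by
\[
\theta^L(\psi)=\frac2{3zL^3}\Big(u,\sum_i\psi_i\,\ee(v_i)\Big),\qquad q^L(\xi)=\frac1{L^2}\Big(u,\sum_i\xi_i\cdot\jj(v_i)\Big).
\]

\begin{theorem}\label{main2}
Let $V=0$, $z\ge1$ and $\lambda>0$. There are a constant $C$ and a function $\eta(z)\to0$ as $z\to\infty$, both depending only on $\gamma$, such that, with $\epsilon=C\lambda^2+\eta(z)$,
\begin{gather}
\kappa_0\,\cE\le\liminf_{L\to\infty}\frac{G_L}L\le\limsup_{L\to\infty}\frac{G_L}L\le(1+\epsilon)\,\kappa_0\,\cE,\label{mainG}\\
\limsup_{L\to\infty}\Big|\theta^L(\psi)-\int_\Omega\theta\psi\Big|\le\sqrt{\epsilon\,\cE}\ \|\psi\|_{H^{-1}(\Omega)},\label{mainT}\\
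\limsup_{L\to\infty}\Big|q^L(\xi)+\kappa_0\int_\Omega\nabla\theta\cdot\xi\Big|\le\kappa_0\sqrt{\epsilon(1+\epsilon)\cE}\ \|\xi\|_{L^2(\Omega)}.\label{mainq}
\end{gather}
For $\gamma=0$ one may take $\eta(z)=Cz^{-1/2}$.
\end{theorem}

Hence the local Fourier law holds with the Boltzmann coefficient when the limits are taken in the order $t\to\infty$, $\delta\to0$, $L\to\infty$, and only then $z\to\infty$, $\lambda\to0$.

These theorems have definite limitations. The random collisions are essential, and we use the fact that $\varphi$ does not vanish. The wall acts through a layer, in place of the pointwise diffuse reflection of \cite{EGKM}. As in the discussion of the Fourier law in \cite{EGKM}, we work at first order in $\delta$. Finally, we do not prove that $G_L/L$ converges at fixed $z$ and $\lambda$. The bounds hold for all its limit points.

\medskip
The proof starts from a Dirichlet principle, which bounds $G_L$ by the $H^{-1}$ norm of the heat current with respect to the noise alone. Principles of this kind are known for the linearized Boltzmann equation \cite{Ce}, for non-reversible Markov chains \cite{GL} and for noisy crystals \cite{BO}. Bounding the conductivity through the noise is also the idea of \cite{BBO}. In a gas, the difficulty is that the noise does not move the particles. It acts on a frozen random network, which has arbitrarily large holes, and its rates vanish when two velocities agree. Moreover the current has a component along products of the conserved quantities, and this component relaxes slowly.

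We decompose the current by conditioning on the momentum and energy of dyadic cubes, in the spirit of the multiscale estimates of \cite{LY,AKM}. In a cube of side $\ell$ the convective part has variance of order one, the relaxation time is $\ell^2$, and there are $(L/\ell)^3$ cubes. This scale therefore contributes $L^3/\ell$. The gain of one power of $\ell$, which is absent in dimensions one and two, pays for the largest hole in the cube. The vanishing rates are harmless because all the functions we invert are polynomials in the velocities. The geometry of the vessel disappears once the exterior is filled with fictitious particles. For Theorem \ref{main2} we first subtract an explicit two-body flux built from $\sL^{-1}\jj$. The same estimate shows that the remainder is smaller by a factor $z^{-1/2}$.

Section 2 collects the facts that we need on Gibbs measures and on Kac's model. In Section 3 we construct the stationary state and prove the Dirichlet principle. Section 4 contains the multiscale estimate, and Section 5 its sharp form for the heat current. The two theorems are proved in Section 6.

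\section{Background}

Throughout, $L$ is large. We write $X\lesssim Y$ if $X\le CY$, where $C$ depends only on $V$, $\gamma$, $\min(z,1)$ and the polynomials which appear in the statement. Constants in $O(\cdot)$ may depend on everything except $L$. We set $\|w\|_v^2=\av{w^2}$, and $\|\cdot\|_p$ is the $L^p(\PP)$ norm. With $d(x)=\operatorname{dist}(x,\partial\Omega_L)$,
\begin{equation}\label{alpha}
e^{-d}\lesssim\alpha\le(1+d)^2e^{-d},\qquad\int_{\Omega_L}(1+d)^ke^{-d}\,dx=O(L^2)\quad\text{for each }k .
\end{equation}

For an array of functions $X=(X_{ij},X_i)$, and for a function $w$, define
\[
\|X\|_*^2=\lambda\,\E\Big\langle\frac1z\sum_{i<j}\varphi_{ij}B_{ij}X_{ij}^2+\sum_i\alpha(x_i)X_i^2\Big\rangle,\qquad\D w=\big((1-\Pi_{ij})w,\,(1-E_i)w\big).
\]
The associated inner product is $(\cdot,\cdot)_*$. We let $\|Y\|_{-1}$ be the least constant such that
\[
\E|\av{Yw}|\le\|Y\|_{-1}\|\D w\|_*
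\]
for all $w$ which lie in $L^2(\nu_N)$ for each $N$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{wall}
\Big\|\sum_iY_i\Big\|_{-1}^2\le\frac1\lambda\,\E\sum_i\frac{\av{Y_i^2}}{\alpha(x_i)}\qquad\text{if }E_iY_i=0\text{ for all }i .
\end{equation}

We enlarge the probability space by an independent Poisson process of intensity $z$ in $\R^3\setminus\Omega_L$, whose points carry independent velocities with law $\mu$. We call these points \emph{bath particles}. A \emph{particle} is a molecule or a bath particle, and $N_Q$ is the number of particles in a set $Q$. Let $R$ be the range of $V$, and let $\rho_k^L$ be the correlation functions of the molecules.

\begin{lemma}\label{gibbs}
If $z_0(V)$ is small enough and $z<z_0(V)$, the following hold. For $V=0$ they hold for all $z$.

(i) We have $\rho_k^L\le z^k$ and $\rho_1^L\ge z/e$. For every bounded measurable $Q$,
\[
\PP\big(N_Q\le z|Q|/10\big)\le e^{-z|Q|/10},\qquad\PP\big(N_Q\ge3z|Q|\big)\le e^{-z|Q|}.
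\]
For a unit cube $I$, $\|N_I\|_p\lesssim_pz$.

(ii) For a function $F$ of the configuration $\mathbf x$ of the molecules,
\[
\operatorname{Var}F\le2\,\E\sum_i|F(\mathbf x)-F(\mathbf x\setminus x_i)|^2 .
\]

(iii) There are a constant $\rho>0$ and a bounded radial function $\rho_2$ such that, for $x,y\in\Omega_L$ with $|x-y|\le R$,
\[
|\rho_1^L(x)-\rho|+|\rho_2^L(x,y)-\rho_2(x-y)|=O(e^{-d(x)}).
\]
\end{lemma}

\begin{proof}
We require $z\int V\le1/2$. The bound $\rho_k^L\le z^k$ follows from $V\ge0$. It gives the moment bound, and also $\E e^{N_Q}\le e^{(e-1)z|Q|}$, hence the upper tail.

Weighting $\PP$ by $e^{-tN_Q}$ changes the activity on $Q$ to $ze^{-t}$. In the weighted measure, the density at $x\in Q\cap\Omega_L$ is $ze^{-t}$ times the mean of $\exp(-\sum_jV(x-x_j))$. By Jensen's inequality this mean is at least $e^{-1}$. Thus $\rho_1^L\ge z/e$ and $-\frac d{dt}\log\E e^{-tN_Q}\ge ze^{-t-1}|Q|$. Integration over $[0,1]$ gives $\E e^{-N_Q}\le e^{-z|Q|/5}$, hence the lower tail.

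Part (ii) is the spectral gap of the continuum Glauber dynamics. For $V\ge0$ this gap is at least $1-z\int(1-e^{-V})$; see \cite{KL} and \cite[Section 7]{BCDP}.

For (iii) we use the Mayer series \cite[Chapter 4]{Ru}. The functions $\rho_1^L,\rho_2^L$ are analytic and bounded in a disc $|z|\le z_1(V)$, uniformly in $L$. Their coefficient of order $m$ is an integral over graphs with $m$ vertices, all linked to the given points by bonds of length at most $R$. If $d(x)>mR$, it therefore equals the infinite volume coefficient, which is invariant under rigid motions. Cauchy's estimate bounds the error by $C(z/z_1)^{d(x)/R}$. It remains to take $z_0\le e^{-R}z_1$.
\end{proof}

For a bounded set $Q$, let $\Pi_Q$ be the conditional expectation given the positions, the velocities outside $Q$, and $\sum_{i\in Q}v_i$, $\sum_{i\in Q}|v_i|^2$. It is an average over a group of orthogonal maps, so it preserves the polynomials of degree at most $m$. The same is true of $\Pi_{ij}$. The spectral gap of Kac's model with uniform scattering \cite[Theorem 1.1]{CGL} reads
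\begin{equation}\label{kac}
\|(1-\Pi_Q)w\|_v^2\le\frac3{N_Q}\sum_{i<j\in Q}\|(1-\Pi_{ij})w\|_v^2,\qquad N_Q\ge2 .
\end{equation}
We call a polynomial $\psi(v)$ \emph{microscopic} if it is orthogonal in $L^2(\mu)$ to $1$, $v$ and $|v|^2$. The components of $\jj$ are microscopic.

\begin{lemma}\label{ensembles}
If $\psi$ is microscopic and $i\in Q$, then $\|\Pi_Q\psi(v_i)\|_v\lesssim1/N_Q$.
\end{lemma}

\begin{proof}
We may assume $n=N_Q\ge2$. Put $U=\frac1n\sum_Qv_j$ and $T=\frac1{3(n-1)}\sum_Q|v_j-U|^2$. Then $v_i=U+\sqrt T\,y$, with $y$ symmetric and independent of $(U,T)$. The vector $\sqrt T\,y$ is Gaussian with variance $1-1/n$, and $\av{T^k}=1+O(1/n)$. So the moments of $y$ differ from those of $\mu$ by $O(1/n)$, and
\[
\Pi_Q\psi(v_i)=\int\psi(U+\sqrt T\,v)\mu(v)\,dv+\frac1nP_n(U,T),
\]
where $P_n$ is a polynomial of bounded degree with bounded coefficients. The integral is a polynomial in $(U,T)$. It vanishes at $(0,1)$ together with its gradient, because $\psi$ is microscopic. Finally, $U$ and $T-1$ are of order $n^{-1/2}$ in every $L^p$.
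\end{proof}

We also use the standard properties of $\sL$ \cite[Chapter 7]{CIP}. It is self-adjoint on $L^2(\mu)$, with kernel spanned by $1,v,|v|^2$, and it has a spectral gap. It differs by a bounded operator from a multiplier comparable to $(1+|v|)^\gamma$. Consequently $a^0=\sL^{-1}\jj$ satisfies $(1+|v|)^\gamma a^0\in L^2(\mu)$, and by isotropy $a^0$ is $v$ times a radial function. Moreover,
\begin{equation}\label{formL}
\av{g\,\sL g}=\tfrac12\big\langle B\,[(1-\Pi)(g+g_*)]^2\big\rangle .
\end{equation}

\section{Stationary State and Dirichlet Principle}

The reflected Hamiltonian flow is defined almost everywhere and preserves $\nu_N$ \cite{MPPP}, so $A$ is skew-adjoint on $L^2(\nu_N)$. Its domain contains the functions which are polynomial in $v$, Lipschitz in $x$, and unchanged by the reflection of a molecule at the wall. We call $f$ \emph{admissible} if, for each $N$, it lies in the domains of $A$ and $S$, and if $\|\D f\|_*<\infty$. \emph{Even} and \emph{odd} refer to the reversal of all the velocities. Let $\zeta$ be the array with $\zeta_{ij}=0$ and $\zeta_i=\vartheta_i\ee(v_i)$.

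\begin{proposition}\label{stationary}
For each $N$, $L$ and sufficiently small $\delta$, there is a unique probability density $\Psi_\delta\in L^2(\nu_N)$ with $\cL_\delta^*\Psi_\delta=0$. It is analytic in $\delta$. Let $u=\partial_\delta\Psi_\delta|_{\delta=0}$ and $X=\D u-\zeta$. Then
\begin{equation}\label{identities}
G_L=\|X\|_*^2,\qquad(Af,u)=(\D f,X)_*\quad\text{for all admissible }f .
\end{equation}
For every even admissible $f$,
\begin{equation}\label{dirichlet}
G_L\le\|\D f-\zeta\|_*^2+\|Af\|_{-1}^2 .
\end{equation}
\end{proposition}

\begin{proof}
In Steps 1 and 2 we fix $N\ge1$. All norms then refer to $\nu_N$, and constants may depend on $N$ and $L$.

\step1 \emph{Inversion of $\cL_0^*$.}
Both $A$ and $S$ commute with functions of the total energy, and $S$ is bounded on each bounded energy shell. So $A+\lambda S$ is an orthogonal sum of maximal dissipative operators, and its adjoint is $-A+\lambda S$. The wall term is bounded. By truncating the energy we find, for $w$ in the domain of $\cL_0^*$ and $f$ in the domains of $A$ and $S$,
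\begin{equation}\label{green}
(\cL_0^*w,w)=-\|\D w\|_*^2,\qquad(\cL_0^*w,f)=(w,Af)-(\D w,\D f)_* .
\end{equation}

Suppose that $w$ has mean zero, and put $r=\cL_0^*w$. Since $\alpha$ is bounded below on $\Omega_L$,
\[
\|w-\av w\|^2\le C\|\D w\|_*^2\le C\|r\|\,\|w\| .
\]
To control $\av w$ we use an elliptic test function, as in \cite{EGKM,DMS}. Let $\mathcal V=\sum_{i<j}V(x_i-x_j)$, and solve
\[
-\Delta\phi+\nabla\mathcal V\cdot\nabla\phi=\av w\quad\text{in }\Omega_L^N
\]
with Neumann conditions. The Neumann Laplacian of the product is a sum of commuting one-body Laplacians, each of which has $H^2$ regularity. Hence $\|\nabla\phi\|_{H^1}\le C\|\av w\|$. The function $f=\sum_iv_i\cdot\nabla_i\phi$ lies in the domain of $A$, as one sees by expanding $\phi$ in products of Neumann eigenfunctions. It satisfies $\av{Af}=-\av w$. The second identity in (\ref{green}) now gives
\[
\|\av w\|\le C\big(\|r\|+\|w-\av w\|+\|\D w\|_*\big).
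\]
Therefore $\|w\|\le C\|\cL_0^*w\|$. The same proof applies to $\cL_0$, so $\cL_0^*$ has a bounded inverse on the functions of mean zero.

\step2 \emph{The stationary state.}
We have $\cL_\delta^*=\cL_0^*+P_\delta$, where
\[
P_\delta w=\lambda\sum_i\alpha(x_i)\Big(\frac{\mu_{1+\delta\vartheta_i}(v_i)}{\mu(v_i)}-1\Big)E_iw .
\]
This operator is bounded and analytic in $\delta$, vanishes at $\delta=0$, and takes values of mean zero. For small $\delta$, the kernel of $\cL_\delta^*$ is thus spanned by the analytic function $\Psi_\delta=1-(\cL_0^*+P_\delta)^{-1}P_\delta1$. The semigroup of $\cL_\delta^*$ preserves positivity and integrals, so $|\Psi_\delta|$ is stationary too. Hence $\Psi_\delta\ge0$.

At first order, $\cL_0^*u=-\lambda\sum_i\alpha(x_i)\vartheta_i\ee(v_i)$. By (\ref{green}), $(\D u,X)_*=0$ and $(Af,u)=(\D f,X)_*$. In particular,
\[
\|X\|_*^2=-(\zeta,X)_*=\|\zeta\|_*^2-(\zeta,\D u)_*\le\|\zeta\|_*^2 .
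\]
These relations can be summed over $N$, and comparison with (\ref{defG}) gives (\ref{identities}).

\step3 \emph{The Dirichlet principle.}
Split $u=u^e+u^o$ into its even and odd parts. Then $X$ is the orthogonal sum of $X^e=\D u^e-\zeta$ and $X^o=\D u^o$. If $f$ is even, $Af$ is odd, and $(Af,u^o)=(\D f,X^e)_*$. Hence
\[
G_L=-(\zeta,X^e)_*=(\D f-\zeta,X^e)_*-(Af,u^o)\le\|\D f-\zeta\|_*\|X^e\|_*+\|Af\|_{-1}\|X^o\|_* .
\]
Since $\|X^e\|_*^2+\|X^o\|_*^2=G_L$, the Cauchy--Schwarz inequality yields (\ref{dirichlet}).
\end{proof}

\section{$H^{-1}$ Estimate along the Dyadic Cubes}

For $k\ge0$ let $\mathcal P_k$ be the partition of $\R^3$ into dyadic cubes of side $2^k$. The letter $I$ always denotes a unit cube of $\mathcal P_0$. In the next proposition, sums run over the molecules, and the coefficients may depend on all their positions.

\begin{proposition}\label{multiscale}
Let $\omega_I\ge0$ be deterministic numbers, of which finitely many are non-zero. The estimate
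\[
\lambda\|Y\|_{-1}^2\lesssim\sum_I\omega_I^2
\]
holds in each of the following cases.

(a) $Y=\sum_ic_i\psi(v_i)$, where $\psi$ is microscopic and $\|\sum_{i\in I}c_i^2\|_2\le\omega_I^2$.

(b) $Y=\sum_{i\ne j}c_{ij}\Gamma(v_i,v_j)$, where $\Gamma$ is a polynomial of mean zero in each variable separately, and $|c_{ij}|\le z^{-1}\varphi_{ij}\omega_I$ for $i\in I$.

(c) $Y=\sum_iW_i\cdot v_i$, where $\|\sum_{i\in I}|W_i|\,\|_4\le\omega_I$ and $\E|\sum_{i\in Q}W_i|^2\le\sum_{I\subset Q}\omega_I^2$ for every dyadic cube $Q$.
\end{proposition}

In the rest of the section, sums over $i,j\in Q$ include the bath particles, whose coefficients $c_i$, $c_{ij}$, $W_i$ are zero. We begin with a spectral gap for the frozen network.

\begin{lemma}\label{gap}
For each dyadic cube $Q$ of side $\ell\ge1$ there is a function $\Lambda_Q\ge1$ of the positions such that
\begin{gather}
\|(1-\Pi_Q)w\|_v^2\lesssim\ell^2\Lambda_Q\,\frac1z\sum_{i<j\in Q}\varphi_{ij}\|(1-\Pi_{ij})w\|_v^2,\label{gap1}\\
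\frac1{N_Q}\lesssim\frac{\Lambda_Q}{z\ell^3}\quad\text{if }N_Q\ge1,\qquad\quad\|\Lambda_Q\|_p\lesssim_p\ell^{1/10}\quad\text{for all }p<\infty .\label{gap2}
\end{gather}
\end{lemma}

\begin{proof}
Call a dyadic length $s\in[1,\ell]$ \emph{regular} if every dyadic subcube of $Q$ of side $s$ contains between $zs^3/10$ and $3zs^3$ particles. If there is a regular length, let $s$ be the smallest one and set $\Lambda_Q=e^{3s}$. Otherwise set $\Lambda_Q=(1+z)\ell^3e^{2\ell}$. The first bound in (\ref{gap2}) is clear.

By Lemma \ref{gibbs}, a given $s$ fails to be regular with probability at most $2\ell^3e^{-zs^3/10}$. This is at most $2e^{-zs^3/20}$ when $s\ge s_0=(60z^{-1}\log2\ell)^{1/3}$. If no length is regular, then $\ell$ itself is not, which has probability at most $2e^{-z\ell^3/10}$. Hence $\E\Lambda_Q^p\lesssim_pe^{6ps_0}\lesssim_p\ell^{p/10}$.

If no length is regular, (\ref{gap1}) follows from (\ref{kac}) and $\varphi_{ij}\gtrsim e^{-2\ell}$. Otherwise we use the path method \cite{DS}. The exchange $T_{ij}$ of $v_i$ and $v_j$ is unitary, and $T_{ij}\Pi_{ij}=\Pi_{ij}$. Therefore $\|T_{ij}w-w\|_v\le2\|(1-\Pi_{ij})w\|_v$. Given distinct particles $i=i_0,i_1,\dots,i_m=j$, the operator $\Pi_{ij}$ is conjugate to $\Pi_{i_{m-1}j}$ by a product of the exchanges $T_{i_{r-1}i_r}$, $r<m$. By telescoping,
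\begin{equation}\label{path}
\|(1-\Pi_{ij})w\|_v^2\le4m\sum_{r=1}^m\|(1-\Pi_{i_{r-1}i_r})w\|_v^2 .
\end{equation}

Let $M=\ell/s$. Join any two subcubes of side $s$ by the path of adjacent subcubes which changes the three coordinates in turn. Its length is at most $3M$, and a given adjacent pair lies on at most $CM^4$ paths. For $i,j$ in different subcubes, average (\ref{path}) over a uniform choice of one particle in each intermediate subcube. The numbers of particles in the subcubes are comparable. Summing over $i,j$ therefore gives
\[
\sum_{i<j\in Q}\|(1-\Pi_{ij})w\|_v^2\lesssim M^5\sum_{i<j\in Q,\ |x_i-x_j|\le3s}\|(1-\Pi_{ij})w\|_v^2 .
\]
On the right $\varphi_{ij}\gtrsim e^{-3s}$, and $N_Q\ge zs^3M^3/10$. Now (\ref{gap1}) follows from (\ref{kac}).
\end{proof}

Next we restore the velocity dependent rates. Define
\[
\mathcal D_Q(w)=\frac1z\sum_{i<j\in Q}\varphi_{ij}\big\langle\min(B_{ij},1)\,[(1-\Pi_{ij})w]^2\big\rangle .
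\]

\begin{lemma}\label{local}
Let $Q$ be a dyadic cube of side $\ell$, and let $Y$ be a polynomial of degree at most $m$ in finitely many velocities, with $\Pi_QY=0$. Then
\begin{equation}\label{local1}
|\av{Yw}|^2\lesssim_m\ell^2\Lambda_Q\,\|Y\|_v^2\,\mathcal D_Q(w).
\end{equation}
If $w$ does not depend on the bath, then for every $k$
\begin{equation}\label{local2}
\lambda\,\E\sum_{Q\in\mathcal P_k}\mathcal D_Q(w)\le\|\D w\|_*^2 .
\end{equation}
\end{lemma}

\begin{proof}
The operator $S_Q=z^{-1}\sum_{i<j\in Q}\varphi_{ij}(1-\Pi_{ij})$ is symmetric. It preserves the finite dimensional space of polynomials of degree at most $m$ annihilated by $\Pi_Q$. By (\ref{gap1}), $Y=S_Qg$ for some $g$ in this space, and $\av{gS_Qg}\lesssim\ell^2\Lambda_Q\|Y\|_v^2$. We have
\[
\av{Yw}=\frac1z\sum_{i<j\in Q}\varphi_{ij}\av{(1-\Pi_{ij})g\ (1-\Pi_{ij})w}.
\]
The function $|v|^{-\gamma}$ is locally integrable, and all norms on the polynomials of degree at most $m$ in $(v_i,v_j)$ are equivalent. Thus $\av{p^2/\min(B_{ij},1)}\lesssim_m\av{p^2}$ for $p=(1-\Pi_{ij})g$. The Cauchy--Schwarz inequality gives (\ref{local1}).

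In (\ref{local2}), pairs of molecules are bounded by the collision part of $\|\D w\|_*^2$, and pairs of bath particles contribute nothing. If $i$ is a molecule and $j$ is in the bath, then $E_iw$ depends on neither $v_i$ nor $v_j$. Hence $\|(1-\Pi_{ij})w\|_v\le\|(1-E_i)w\|_v$. Finally, the mean over the bath of $z^{-1}\sum_j\varphi_{ij}$ is $\alpha(x_i)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{multiscale}]

\step1 \emph{Decomposition.}
Set $Y_{-1}=Y$ and $Y_k=\prod_{Q\in\mathcal P_k}\Pi_QY$. Each $Y_k$ is a polynomial in finitely many velocities, of degree at most that of $Y$. Let $\tilde Y_k$ be the average of $Y$ over the permutations of the velocities within the cubes of $\mathcal P_k$. Then $Y_k=\prod_{Q\in\mathcal P_k}\Pi_Q\tilde Y_k$. Because of the bath, the number of particles in the cube of any given molecule tends to infinity with $k$. In each of the three cases it follows that $\|\tilde Y_k\|_v\to0$, so $\|Y_k\|_v\to0$ almost surely.

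Order the cubes of $\mathcal P_k$. The projections $\Pi_Q$ commute, and
\[
Y_{k-1}-Y_k=\sum_{Q\in\mathcal P_k}\Delta_Q,\qquad\Delta_Q=\Big(\prod_{Q'<Q}\Pi_{Q'}\Big)(1-\Pi_Q)Y_{k-1}.
\]
We have $\Pi_Q\Delta_Q=0$ and $\|\Delta_Q\|_v\le\|(1-E_Q)Y_{k-1}\|_v$, where $E_Q=\prod_{i\in Q}E_i$. Apply (\ref{local1}) to each $\Delta_Q$, then the Cauchy--Schwarz inequality and (\ref{local2}). This gives
\begin{equation}\label{series}
\sqrt\lambda\,\|Y\|_{-1}\lesssim\sum_{k\ge0}2^k\sqrt{\Sigma_k},\qquad\Sigma_k=\sum_{Q\in\mathcal P_k}\E\big[\Lambda_Q\|(1-E_Q)Y_{k-1}\|_v^2\big].
\end{equation}
With $\ell=2^k$, it is enough to show that
\begin{equation}\label{claim}
\Sigma_k\lesssim\ell^{-5/2}\sum_I\omega_I^2 .
\end{equation}

For $k=0$, the quantity $\|(1-E_I)Y\|_v^2$ is bounded in the three cases by a constant times
\[
\sum_{i\in I}c_i^2,\qquad\sum_{i\in I\text{ or }j\in I}c_{ij}^2,\qquad\sum_{i\in I}|W_i|^2,
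\]
respectively. So (\ref{claim}) follows from H\"older's inequality, (\ref{gap2}) and $\|N_I\|_p\lesssim_pz$. From now on $k\ge1$, and $Q',Q''$ denote non-empty cubes of $\mathcal P_{k-1}$.

\step2 \emph{Case (a).}
For $i\in Q'$, the function $\Pi_{Q'}\psi(v_i)$ does not depend on $i$. These functions have mean zero and are independent for different $Q'$. By Lemma \ref{ensembles} and (\ref{gap2}),
\[
\|(1-E_Q)Y_{k-1}\|_v^2\lesssim\sum_{Q'\subset Q}\frac1{N_{Q'}^2}\Big(\sum_{i\in Q'}c_i\Big)^2\lesssim\ell^{-3}\sum_{Q'\subset Q}\Lambda_{Q'}\sum_{i\in Q'}c_i^2 .
\]
Since $\|\Lambda_Q\Lambda_{Q'}\|_2\lesssim\ell^{1/2}$, we obtain (\ref{claim}).

\step3 \emph{Case (b).}
The operator $E_Q$ commutes with every $\Pi_{Q'}$, so we may replace $Y_{k-1}$ by $\tilde Y_{k-1}$. The coefficients $\tilde c_{ij}$ of the latter are the averages of $c_{ij}$ over the blocks $Q'\times Q''$. Terms belonging to different pairs $\{i,j\}$ are orthogonal. With $c_{Q'Q''}=\sum_{i\in Q',j\in Q''}|c_{ij}|$, we get
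\[
\|(1-E_Q)\tilde Y_{k-1}\|_v^2\lesssim\sum_{i\in Q\text{ or }j\in Q}\tilde c_{ij}^{\,2}\lesssim\sum_{Q'\subset Q\text{ or }Q''\subset Q}\frac{c_{Q'Q''}^2}{N_{Q'}N_{Q''}} .
\]
By (\ref{gap2}) and H\"older's inequality,
\[
\Sigma_k\lesssim\frac{\ell^{1/2}}{(z\ell^3)^2}\sum_{Q',Q''}\|c_{Q'Q''}\|_4^2 .
\]
The hypothesis on $c_{ij}$ and the bound $\|N_IN_{I'}\|_4\lesssim z^2$ give $\sum_{Q''}\|c_{Q'Q''}\|_4\lesssim z\sum_{I\subset Q'}\omega_I$. The square of the right side is at most $z^2\ell^3\sum_{I\subset Q'}\omega_I^2$. This proves (\ref{claim}).

\step4 \emph{Case (c).}
Put $W_{Q'}=\sum_{i\in Q'}W_i$. Since $\Pi_{Q'}v_i$ is the mean velocity of $Q'$,
\[
\|(1-E_Q)Y_{k-1}\|_v^2=\sum_{Q'\subset Q}\frac{|W_{Q'}|^2}{N_{Q'}}\lesssim\ell^{-3}\sum_{Q'\subset Q}\Lambda_{Q'}|W_{Q'}|^2 .
\]
Let $\Lambda=\Lambda_Q\Lambda_{Q'}$. By (\ref{gap2}) with large $p$, $\|\Lambda\mathbf 1_{\Lambda>\sqrt\ell}\|_2\lesssim\ell^{-3}$. Also $\|W_{Q'}\|_4^2\le\ell^3\sum_{I\subset Q'}\omega_I^2$. Therefore
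\[
\E\big[\Lambda|W_{Q'}|^2\big]\le\sqrt\ell\ \E|W_{Q'}|^2+\|\Lambda\mathbf 1_{\Lambda>\sqrt\ell}\|_2\|W_{Q'}\|_4^2\lesssim\sqrt\ell\sum_{I\subset Q'}\omega_I^2 ,
\]
and (\ref{claim}) holds again.
\end{proof}

\section{Sharp Estimate of the Heat Current}

For the Kac gas we can determine the constant in Proposition \ref{multiscale} when $Y$ is the heat current.

\begin{proposition}\label{sharp}
Let $V=0$ and $z\ge1$. There is $\eta(z)\to0$, depending only on $\gamma$, such that for every smooth vector field $\xi$ on $\overline\Omega$ the current $J_\xi=L^{-1}\sum_i\xi_i\cdot\jj(v_i)$ satisfies
\[
\limsup_{L\to\infty}\frac1L\|J_\xi\|_{-1}^2\le(1+\eta(z))\,\kappa_0\,\|\xi\|_{L^2(\Omega)}^2 .
\]
For $\gamma=0$ one may take $\eta(z)=Cz^{-1/2}$.
\end{proposition}

We need a polynomial approximation of the Chapman--Enskog flux.

\begin{lemma}\label{flux}
For every $\tau>0$ there is an $\R^3$-valued polynomial $p(v,v_*)$, symmetric in $v$ and $v_*$, such that
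\[
\Pi p=0,\qquad\int p\,\mu(v_*)dv_*=\jj(v),\qquad\frac12\Big\langle\frac{(e\cdot p)^2}B\Big\rangle\le(\kappa_B+\tau)|e|^2\quad\text{for all }e\in\R^3 .
\]
For $\gamma=0$ we may take $\tau=0$.
\end{lemma}

\begin{proof}
By (\ref{formL}), $p^0=B(1-\Pi)(a^0+a^0_*)$ has the three properties with $\tau=0$. If $\gamma=0$ it is a polynomial, because $\sL$ then preserves the polynomials of degree at most three.

In general $p^0$ belongs to $\mathcal H=L^2((1+B^{-1})\mu\mu_*)$. Polynomials are dense in $\mathcal H$, since the weight has exponential moments. Symmetrization and $1-\Pi$ are contractions of $\mathcal H$ which preserve polynomials. So there is a symmetric polynomial $p^1$ with $\Pi p^1=0$, as close to $p^0$ in $\mathcal H$ as we wish.

The polynomial $r=\jj-\int p^1\mu_*dv_*$ is microscopic, and $\|r\|_v\le\|p^0-p^1\|_{\mathcal H}$. Let $\sL_0$ be the operator $\sL$ with $\gamma=0$. It preserves degrees and has a spectral gap, so $b=\sL_0^{-1}r$ is a polynomial with $\|b\|_v\le C\|r\|_v$. Set
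\[
p=p^1+(1-\Pi)(b+b_*).
\]
The first two properties hold exactly. Since $\sup_v\int B^{-1}\mu_*dv_*<\infty$, the correction has $\mathcal H$ norm at most $C\|r\|_v$, with $C$ independent of the degree. This gives the third property.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Fix $\tau$ and $p$ as in Lemma \ref{flux}. Put $\xi_{ij}=\frac12(\xi_i+\xi_j)$ and
\[
Y^0=\frac1z\sum_{i<j}\varphi_{ij}\,\xi_{ij}\cdot p(v_i,v_j).
\]
Since $\Pi p=0$, in the $(i,j)$ term of $\av{Y^0w}$ we may replace $w$ by $(1-\Pi_{ij})w$. The positions form a Poisson process, and $\int\varphi=1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{Y0}
\|Y^0\|_{-1}^2\le\frac1{\lambda z}\,\E\sum_{i<j}\varphi_{ij}\Big\langle\frac{(\xi_{ij}\cdot p)^2}{B_{ij}}\Big\rangle\le\frac z\lambda(\kappa_B+\tau)L^3\|\xi\|_{L^2(\Omega)}^2 .
\end{equation}

Write $p=\jj(v)+\jj(v_*)+\Gamma(v,v_*)$. Then $\Gamma$ is symmetric and has mean zero in each variable, and
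\[
LJ_\xi-Y^0=\sum_ic_i\cdot\jj(v_i)-\frac1{2z}\sum_{i\ne j}\varphi_{ij}\,\xi_i\cdot\Gamma(v_i,v_j),\qquad c_i=\xi_i-\frac1z\sum_{j\ne i}\varphi_{ij}\xi_{ij}.
\]
For a unit cube $I$ meeting $\Omega_L$, let $m_I$ be the supremum of $|\xi(x/L)|$ over $I\cap\Omega_L$. Proposition \ref{multiscale}(b) applies to the second sum with $\omega_I=m_I$.

For the first sum, condition on the presence of a molecule at $x_i=x$. The others still form a Poisson process. Thus $1-z^{-1}\sum_{j\ne i}\varphi_{ij}$ has mean $\alpha(x)$, and its fluctuation is at most $Cz^{-1/2}$ in $L^8$. Moreover $\xi_{ij}-\xi_i=O(|x_i-x_j|/L)$. So the conditional $L^8$ norm of $c_i$ is at most $Cm_Iz^{-1/2}+O(\alpha(x)+L^{-1})$. Using $(\sum_{i\in I}|c_i|^2)^2\le N_I\sum_{i\in I}|c_i|^4$, we find
\[
\Big\|\sum_{i\in I}|c_i|^2\Big\|_2\le Cm_I^2+O\Big(\sup_{I\cap\Omega_L}\alpha^2+L^{-2}\Big).
\]
We apply Proposition \ref{multiscale}(a), and use (\ref{alpha}) and $\sum_Im_I^2=L^3\|\xi\|^2_{L^2(\Omega)}+O(L^2)$. The result is
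\[
\lambda\|LJ_\xi-Y^0\|_{-1}^2\le C_\tau^2L^3\|\xi\|_{L^2(\Omega)}^2+O(L^2),
\]
where $C_\tau$ does not depend on $z\ge1$. Together with (\ref{Y0}), this proves the proposition with
\[
1+\eta(z)=\kappa_B^{-1}\inf_\tau\big(\sqrt{\kappa_B+\tau}+C_\tau z^{-1/2}\big)^2 .
\]
\end{proof}

\section{Conductance and Fourier Law}

\begin{proof}[Proof of Theorem \ref{main1}]

\step1 \emph{The trial function.}
With $\rho,\rho_2$ from Lemma \ref{gibbs}, let
\[
h=\frac52+\frac1\rho\int_{\R^3}\Big(\frac12V(y)-\frac16\,y\cdot\nabla V(y)\Big)\rho_2(y)\,dy .
\]
This is the enthalpy per molecule. We use (\ref{dirichlet}) with the even admissible function
\begin{equation}\label{trial}
f=\sum_i\theta_i\Big(\frac{|v_i|^2}2+\frac12\sum_{j\ne i}V(x_i-x_j)-h\Big).
\end{equation}
The array $Z=\D f-\zeta$ has the entries
\[
Z_{ij}=\tfrac12(\theta_i-\theta_j)\big(\ee(v_i)-\ee(v_j)\big),\qquad Z_i=(\theta_i-\vartheta_i)\ee(v_i).
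\]
Since $\theta_i-\vartheta_i=O(d(x_i)/L)$, it follows from (\ref{alpha}) and $\rho_2^L\le z^2$ that
\begin{equation}\label{Z}
\|Z\|_*^2\le C_\gamma\,\lambda zL\,\cE+O(1).
\end{equation}
A direct computation gives $Af=J_{\nabla\theta}+\sum_iW_i\cdot v_i$. Here $J_\xi=L^{-1}\sum_i\xi_i\cdot\jj(v_i)$ as before, and
\[
W_i=\frac{(\nabla\theta)_i}L\Big(\frac52-h+\frac12\sum_{j\ne i}V(x_i-x_j)\Big)-\frac12\sum_{j\ne i}(\theta_i-\theta_j)\nabla V(x_i-x_j).
\]
By Proposition \ref{multiscale}(a), $\lambda\|J_{\nabla\theta}\|_{-1}^2\lesssim zL\cE+O(1)$. If $V=0$, then $W_i=0$ and the upper bound is proved.

\step2 \emph{The potential part of the current.}
Let $V\ne0$. In the rest of this proof, constants depend on $z$. Let $\overline W(x)$ be the mean of $W_i$ given $x_i=x$. It is expressed through $\rho_1^L$ and $\rho_2^L$. By Lemma \ref{gibbs}, replacing these by $\rho$ and $\rho_2$, and $\Omega_L$ by $\R^3$, costs $O(L^{-1}e^{-d(x)})$. We then expand $\theta$ around $x/L$. The first order terms cancel by the choice of $h$, and the second order term vanishes because $\nabla V$ is odd. Hence
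\[
\overline W=W^b+W^r,\qquad W^b=O(L^{-1}e^{-d}),\qquad W^r=O(L^{-3}).
\]
By (\ref{wall}) and (\ref{alpha}), $\|\sum_iW^b(x_i)\cdot v_i\|_{-1}^2=O(1)$.

Put $\tilde W_i=W_i-W^b(x_i)$. For the unit cubes meeting $\Omega_L$, choose
\[
\omega_I=CL^{-1}\sup_{I\cap\Omega_L}|(\nabla\theta)(x/L)|+C'\Big(L^{-3/2}+L^{-1}\sup_{I\cap\Omega_L}e^{-d}\Big),
\]
where $C=C(V,z)$ and $C'=O(1)$ are large. Then $\sum_I\omega_I^2\lesssim L\cE+O(1)$. We check the hypotheses of Proposition \ref{multiscale}(c), up to a constant factor.

If $x_i\in I$, then $|\tilde W_i|\lesssim\omega_I(1+N_{B(x_i,R)})$. This gives the $L^4$ hypothesis. Removing a molecule at $x$ changes $\sum_{i\in Q}\tilde W_i$ by at most a constant times
\[
(1+N_{B(x,R)})\sum_{I\subset Q,\ \operatorname{dist}(x,I)\le R}\omega_I .
\]
By Lemma \ref{gibbs}(ii), the variance of this sum is $\lesssim\sum_{I\subset Q}\omega_I^2$. Its mean is $O(nL^{-3})$, where $n=O(L^3)$ is the number of unit cubes of $Q$ which meet $\Omega_L$. The squared mean is thus $O(nL^{-3})$, which is at most $\sum_{I\subset Q}\omega_I^2$ for large $C'$.

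We conclude that $\lambda\|Af\|_{-1}^2\lesssim L\cE+O(1)$. With (\ref{Z}) and (\ref{dirichlet}), this proves the upper bound.

\step3 \emph{The lower bound.}
Let $U_i=\av{u\,\ee(v_i)}$. Since $\Pi_{ij}(\ee(v_i)-\ee(v_j))=0$,
\[
U_i-U_j=\av{X_{ij}(\ee(v_i)-\ee(v_j))},\qquad U_i-\tfrac32\vartheta_i=\av{X_i\,\ee(v_i)}.
\]
By (\ref{identities}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{network}
\E\sum_{i<j}\varphi_{ij}(U_i-U_j)^2+\E\sum_i\alpha(x_i)\big(U_i-\tfrac32\vartheta_i\big)^2\lesssim G_L/\lambda .
\end{equation}

We interpolate the values $U_i$. For $y\in\overline{\Omega_L}$ put $k_i=e^{-2|y-x_i|}$ and $K=\sum_ik_i$, the sum being over the molecules. Define
\[
T(y)=\E\Big[K^{-1}\sum_ik_iU_i\,;\ N\ge1\Big].
\]
For large $L$ we have $|B(y,r)\cap\Omega_L|\ge\min(r,c_\Omega L)^3$. Lemma \ref{gibbs}(i), applied to the distance from $y$ to the nearest molecule, gives $\E[K^{-2};N\ge1]\lesssim1$. Furthermore,
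\[
\Big|\nabla_y\Big(K^{-1}\sum_ik_iU_i\Big)\Big|\le\frac2{K^2}\sum_{i,j}k_ik_j|U_i-U_j|\le\frac2K\Big(\sum_{i,j}k_ik_j(U_i-U_j)^2\Big)^{1/2},
\]
and $\int k_ik_j\,dy\lesssim\varphi_{ij}$. Hence (\ref{network}) implies $\int_{\Omega_L}|\nabla T|^2\lesssim G_L/\lambda$.

Write $\theta_L(y)=\theta(y/L)$. For $y\in\partial\Omega_L$ we have $\vartheta_i-\theta_L(y)=O(|x_i-y|/L)$, and therefore
\[
\big|T(y)-\tfrac32\theta_L(y)\big|^2\lesssim\E\sum_ik_i\big(U_i-\tfrac32\vartheta_i\big)^2+O(L^{-2}).
\]
Now $\int_{\partial\Omega_L}k_i\,dS=O(\alpha(x_i))$. By (\ref{network}) and the upper bound already proved, $T-\frac32\theta_L$ has norm $O(\sqrt L)$ in $L^2(\partial\Omega_L)$. The norm of $\partial_n\theta_L$ there is $O(1)$. Green's formula gives
\[
\tfrac32L\cE=\int_{\Omega_L}\nabla T\cdot\nabla\theta_L-\int_{\partial\Omega_L}\big(T-\tfrac32\theta_L\big)\partial_n\theta_L\lesssim\sqrt{G_L/\lambda}\,\sqrt{L\cE}+O(\sqrt L).
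\]
We divide by $L$ and let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Now $f=\sum_i\theta_i(\ee(v_i)-1)$ and $Af=J_{\nabla\theta}$. The upper bound in (\ref{mainG}) follows from (\ref{dirichlet}), (\ref{Z}) and Proposition \ref{sharp}. In particular, $\|\D(u-f)\|_*=\|X-Z\|_*=O(\sqrt L)$.

\step1 \emph{Odd test functions.}
Approximate $a^0$ in $L^2((1+|v|)^\gamma\mu)$ by $a=P(|v|^2)v$, where $P$ is a polynomial and $\av{a_1v_1}=0$. After multiplying $a$ by a constant, we have
\[
\av{a_k\,\sL a_l}=\av{a_k\,\jj_l}=\kappa\,\delta_{kl},
\]
with $\kappa\le\kappa_B$ as close to $\kappa_B$ as we wish. It follows that $v_ka_l=\frac23\kappa\delta_{kl}\ee+m_{kl}$, where $m_{kl}$ is microscopic.

Let $\chi$ be a Lipschitz function of $d(x)$, equal to $0$ for $d\le1$ and to $1$ for $d\ge2$. For a smooth field $\xi$, the function
\[
g_\xi=\frac1L\sum_i\chi(x_i)\,\xi_i\cdot a(v_i)
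\]
is odd and admissible. Poisson averages, (\ref{formL}) and (\ref{alpha}) give
\begin{equation}\label{gram}
(\D g_\xi,\D g_{\xi'})_*=\lambda\kappa zL\int_\Omega\xi\cdot\xi'+O(1),\qquad(g_\xi,J_{\xi'})=\kappa zL\int_\Omega\xi\cdot\xi'+O(1).
\end{equation}
Moreover,
\[
Ag_\xi=\frac{2\kappa}{3L^2}\sum_i(\operatorname{div}\xi)_i\,\ee(v_i)+\frac1{L^2}\sum_{i,k,l}(\partial_k\xi_l)_i\,m_{kl}(v_i)+Y^b .
\]
Here $Y^b$ is a sum of the mean zero polynomials $v_ka_l$, evaluated at $v_i$, with coefficients $O(L^{-1}\mathbf 1_{d(x_i)\le2})$. The last two terms have $\|\cdot\|_{-1}$ norm $O(1)$, by Proposition \ref{multiscale}(a) and (\ref{wall}).

By (\ref{identities}) and parity,
\[
(\D g_\xi,X^o)_*=(Ag_\xi,u)=-(g_\xi,Af)+(Ag_\xi,u-f).
\]
Since $(f,\sum_i\psi_i\ee(v_i))=\frac32zL^3\int_\Omega\theta\psi$, we arrive at
\begin{equation}\label{key}
(\D g_\xi,X^o)_*=\kappa zL\Big\{-\int_\Omega\xi\cdot\nabla\theta+\theta^L(\operatorname{div}\xi)-\int_\Omega\theta\operatorname{div}\xi\Big\}+O(\sqrt L).
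\end{equation}

\step2 \emph{The conductance.}
Put $w=u^o+\lambda^{-1}g_{\nabla\theta}$. Use (\ref{gram}) and (\ref{key}) with the divergence free field $\xi=\nabla\theta$. They give
\[
0\le\|\D w\|_*^2=\|X^o\|_*^2-\frac{\kappa z}\lambda L\cE+O(\sqrt L).
\]
Since $\|X^o\|_*^2\le G_L$, the lower bound in (\ref{mainG}) follows on letting $\kappa\to\kappa_B$. From the upper bound we also get
\begin{equation}\label{small}
\limsup_{L\to\infty}\frac1L\|\D w\|_*^2\le\frac z\lambda\big((1+\epsilon)\kappa_B-\kappa\big)\cE .
\end{equation}

\step3 \emph{The temperature.}
Given $\psi$, solve $\Delta\phi=\psi$ in $\Omega$ with $\phi=0$ on $\partial\Omega$, and take $\xi=\nabla\phi$. Then $\|\xi\|_{L^2(\Omega)}=\|\psi\|_{H^{-1}(\Omega)}$. By (\ref{gram}) and (\ref{key}),
\[
\kappa zL\Big\{\theta^L(\psi)-\int_\Omega\theta\psi\Big\}=(\D g_\xi,\D w)_*+O(\sqrt L).
\]
We bound the right side by the Cauchy--Schwarz inequality, using (\ref{gram}) and (\ref{small}). Letting $L\to\infty$ and then $\kappa\to\kappa_B$ gives (\ref{mainT}).

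\step4 \emph{The heat flux.}
The current $J_\xi$ is odd, so by (\ref{gram})
\[
q^L(\xi)=\frac1L(J_\xi,u^o)=-\frac{\kappa z}\lambda\int_\Omega\nabla\theta\cdot\xi+\frac1L(J_\xi,w)+O(L^{-1}).
\]
We have $|(J_\xi,w)|\le\|J_\xi\|_{-1}\|\D w\|_*$. Proposition \ref{sharp} and (\ref{small}) yield (\ref{mainq}) as $\kappa\to\kappa_B$.
\end{proof}

\begin{thebibliography}{MPPP}\small
\bibitem[AKM]{AKM} S. Armstrong, T. Kuusi, J.-C. Mourrat, \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}, Springer, 2019.
\bibitem[BBO]{BBO} G. Basile, C. Bernardin, S. Olla, Thermal conductivity for a momentum conservative model, \emph{Comm. Math. Phys.} 287 (2009).
\bibitem[BO]{BO} C. Bernardin, S. Olla, Transport properties of a chain of anharmonic oscillators with random flip of velocities, \emph{J. Stat. Phys.} 145 (2011).
\bibitem[BLR]{BLR} F. Bonetto, J. L. Lebowitz, L. Rey-Bellet, Fourier's law: a challenge to theorists, in \emph{Mathematical Physics 2000}, Imperial College Press.
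\bibitem[BCDP]{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta, Spectral gap estimates for interacting particle systems via a Bochner-type identity, \emph{J. Funct. Anal.} 232 (2006).
\bibitem[CPW]{CPW} S. Caprino, M. Pulvirenti, W. Wagner, Stationary particle systems approximating stationary solutions to the Boltzmann equation, \emph{SIAM J. Math. Anal.} 29 (1998).
\bibitem[CGL]{CGL} E. Carlen, J. Geronimo, M. Loss, Determination of the spectral gap in the Kac model for physical momentum and energy conserving collisions, \emph{SIAM J. Math. Anal.} 40 (2008).
\bibitem[Ce]{Ce} C. Cercignani, A variational principle for boundary value problems in kinetic theory, \emph{J. Stat. Phys.} 1 (1969).
\bibitem[CIP]{CIP} C. Cercignani, R. Illner, M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.
\bibitem[DHM]{DHM} Y. Deng, Z. Hani, X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.
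\bibitem[DS]{DS} P. Diaconis, L. Saloff-Coste, Comparison techniques for random walk on finite groups, \emph{Ann. Probab.} 21 (1993).
\bibitem[DMS]{DMS} J. Dolbeault, C. Mouhot, C. Schmeiser, Hypocoercivity for linear kinetic equations conserving mass, \emph{Trans. Amer. Math. Soc.} 367 (2015).
\bibitem[EGKM]{EGKM} R. Esposito, Y. Guo, C. Kim, R. Marra, Non-isothermal boundary in the Boltzmann theory and Fourier law, \emph{Comm. Math. Phys.} 323 (2013).
\bibitem[ELM]{ELM} R. Esposito, J. L. Lebowitz, R. Marra, Hydrodynamic limit of the stationary Boltzmann equation in a slab, \emph{Comm. Math. Phys.} 160 (1994); The Navier--Stokes limit of stationary solutions of the nonlinear Boltzmann equation, \emph{J. Stat. Phys.} 78 (1995).
\bibitem[EMY]{EMY} R. Esposito, R. Marra, H.-T. Yau, Navier--Stokes equations for stochastic particle systems on the lattice, \emph{Comm. Math. Phys.} 182 (1996).
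\bibitem[GL]{GL} A. Gaudilli\`ere, C. Landim, A Dirichlet principle for non reversible Markov chains and some recurrence theorems, \emph{Probab. Theory Related Fields} 158 (2014).
\bibitem[KL]{KL} Yu. Kondratiev, E. Lytvynov, Glauber dynamics of continuous particle systems, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 41 (2005).
\bibitem[LY]{LY} C. Landim, H.-T. Yau, Fluctuation--dissipation equation of asymmetric simple exclusion processes, \emph{Probab. Theory Related Fields} 108 (1997).
\bibitem[La]{La} O. E. Lanford, Time evolution of large classical systems, \emph{Lecture Notes in Physics} 38, Springer, 1975.
\bibitem[LHL]{LHL} R. Luo, L. Huang, S. Lepri, Heat conduction in a three-dimensional momentum-conserving fluid, arXiv:2104.14747.
\bibitem[MPPP]{MPPP} C. Marchioro, A. Pellegrinotti, E. Presutti, M. Pulvirenti, On the dynamics of particles in a bounded region: a measure theoretical approach, \emph{J. Math. Phys.} 17 (1976).
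\bibitem[OVY]{OVY} S. Olla, S. R. S. Varadhan, H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, \emph{Comm. Math. Phys.} 155 (1993).
\bibitem[Ru]{Ru} D. Ruelle, \emph{Statistical Mechanics: Rigorous Results}, Benjamin, 1969.
\end{thebibliography}

\end{document}
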